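# Simple groups whose squares need an extra generator

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every n ≥ 2 we construct an infinite simple group S of rank n such that S × S has rank n+1. This solves a 1978 problem of Wiegold and Wilson. Every generating n-tuple of S is the image of a basis of the free group Fₙ.

## 1. Introduction

Write rk G for the least number of generators of G. Wiegold and Wilson [WW] proved that every finitely generated infinite simple group S satisfies

rk S ≤ rk Sᵏ ≤ rk S + 1 for all k ≥ 1.

They left open whether rk(S × S) = rk S + 1 can occur. The problem has been called "irreducibly difficult" [WW, Ob]. Coulon and Fournier-Facio [CF] record that no such S with a non-constant sequence rk Sᵏ seems to be known, and I know of no later example.

If rk S = n, then S × S needs n+1 generators exactly when the set 𝒩 of normal subgroups of Fₙ with quotient S has one element. Wiegold posed two weaker problems about the action of Aut(Fₙ) on 𝒩.

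- Can it have a fixed point [Ko, 6.45]? Coulon and Fournier-Facio [CF] proved that it can. This is the closest previous result, but it gives no control over the other elements of 𝒩.
- Can it be transitive when n = 2 [Ko, 16.100]? Garion and Glasner [GG] proved the analogue for n ≥ 4.

Infinite simple groups of large rank were constructed by Guba [Gu] and Osin–Thom [OT]. We solve the original problem, and with it Problem 16.100.

**Theorem.** For every n ≥ 2 there are continuum many pairwise non-isomorphic infinite simple groups S = Fₙ/N, with N characteristic, such that:

1. rk S = n, and every generating n-tuple of S is the image of a basis of Fₙ;
2. rk Sᵏ = n+1 for every k ≥ 2;
3. every proper subgroup of S of rank at most n is free;
4. the natural map Out(Fₙ) → Out(S) is an isomorphism.

**Method and credits.** We start from the idea of Genevois [Ge]. If g is elliptic in no cyclic splitting, then the Paulin–Rips argument shows that its stabiliser in the automorphism group is virtually generated by conjugation by g. This rigidity yields acylindricity for the whole automorphism group.

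Genevois and Horbez [GH] proved that Aut(Fₙ) is acylindrically hyperbolic. We need more, and use Genevois's idea to build an acylindrical action that distinguishes Fₙ from all its proper subgroups of rank at most n. We then perform small cancellation in Aut(Fₙ), as in [CF].

The main new point is that the relators can be chosen so that no proper subgroup of rank at most n ever becomes the whole group. This uses the graph surgery of Arzhantseva–Olshanskii [AO] (see also [KS]) and Nielsen reduction in the spirit of Kapovich–Weidmann [KW].

## 2. Tools

Graphs are connected, and δ-hyperbolic means that triangles are δ-slim. We use freely the stability of quasi-geodesics, the local-to-global principle, and the basic properties of projections to quasi-convex sets [CDP].

Let A act acylindrically and vertex-transitively on a hyperbolic graph X with base vertex o. Each loxodromic g lies in a unique maximal virtually cyclic subgroup E(g), which contains the centralisers of all non-trivial powers of g. Two elements are *commensurable* if they have non-trivial powers that are conjugate in A.

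**(F1)** [DGO, §6.1] Given loxodromics g, g′ and ε > 0, there is D with the following property. If α ∈ A and the ε-neighbourhoods of ⟨g⟩o and α⟨g′⟩o meet in a set of diameter greater than D, then g and g′ are commensurable. If moreover g = g′, then α ∈ E(g).

**(F2)** [Os, Theorem 1.1, Lemma 7.2] A subgroup that has unbounded orbits and is not virtually cyclic is non-elementary. So is every infinite normal subgroup of a non-elementary subgroup. A non-elementary subgroup has finite centraliser.

**(F3)** [Hu, Lemma 5.5, Corollary 5.7] A non-elementary subgroup normalises a unique maximal finite subgroup of A. If that finite subgroup is trivial, the non-elementary subgroup contains arbitrarily many pairwise non-commensurable loxodromics g with E(g) = ⟨g⟩.

Let r be loxodromic with stable translation length ℓ. An *axis* of r is a (1,c)-quasi-geodesic Y: ℝ → X with d(rY(t), Y(t+ℓ)) ≤ c, where c depends only on δ. Let π_Y(x) ∈ ℝ be the parameter of a nearest point of Y to x, and put d_Y(x,y) = |π_Y(x) − π_Y(y)|.

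**Small cancellation theorem.** Given the action and λ > 0, there are μ, ℓ₀ > 0 with the following property. Suppose that ℓ ≥ ℓ₀ and that diam π_Y(αY) ≤ μℓ for all α ∈ A∖⟨r⟩. Let K be the normal closure of r in A. Then:

- **(SC1)** X/K is hyperbolic, and A/K acts acylindrically on it.
- **(SC2)** Every finite subgroup of A/K is the image of a finite subgroup of A.
- **(SC3)** If x ∈ X and 1 ≠ k ∈ K, then d_{αY}(x,kx) ≥ (1−λ)ℓ for some α ∈ A.

For hyperbolicity and (SC2) see [C1, Propositions 6.7, 6.12]. For acylindricity see [DGO, Propositions 5.33, 5.40]. Statement (SC3) is Greendlinger's lemma [C2, §3.2]; see [LS] for the theory in the acylindrical setting.

These sources rescale X and attach cones of fixed radius along the translates of Y. In the quotient the cones have uniformly bounded bases and trivial stabilisers, so the quotient space is equivariantly quasi-isometric to X/K. After rescaling, the error in Greendlinger's lemma is a fixed constant, which is at most λℓ for small μ and large ℓ₀.

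**Projection complex theorem** [BBFS, Theorems 1.1, 4.1 and Corollary 3.7]. Let a group act on a set 𝐘. For each Y ∈ 𝐘 let d_Y be a symmetric function on pairs in 𝐘∖{Y} that satisfies the triangle inequality. Assume that this family is invariant and that, for some θ and all distinct Y, Z, V:

- **(P0)** d_Y(Z,Z) ≤ θ;
- **(P1)** min{d_Y(V,Z), d_Z(V,Y)} ≤ θ;
- **(P2)** for given V and Z, only finitely many Y satisfy d_Y(V,Z) > θ.

Then the group acts on a quasi-tree with vertex set 𝐘. There is a constant K₀ such that at most 2d(V,Z) elements Y satisfy d_Y(V,Z) > K₀. If the common stabilisers of pairs of distinct elements of 𝐘 have bounded finite order, then the action is acylindrical.

## 3. The induction

Fix n ≥ 2. Let F = Fₙ have basis x₁,…,xₙ, and identify F with Inn(F). Let N ≤ F be normal in Aut(F), and put A = Aut(F)/N and H = F/N. Suppose that A acts acylindrically and vertex-transitively on a hyperbolic graph (X,o).

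A subgroup U is **L-small** if it is a proper subgroup of H and has a free basis of at most n elements, each moving o by at most L. The action is **good** if:

- **(G0)** the centraliser of H in A is trivial;
- **(G1)** rk H = n, every generating n-tuple of H is the image of a basis of F, and every proper subgroup of H of rank at most n is free;
- **(G2)** for each L, the orbits Uo of the L-small subgroups are uniformly quasi-convex;
- **(G3)** for each L there is h ∈ H with d(ho,Uo) > L for all L-small U.

In this case H is torsion-free and non-cyclic by (G1), and has unbounded orbits by (G3). So H is non-elementary.

**Proposition A.** For N = 1 there is a good action.

**Proposition B.** Suppose that the action is good. Let Q be a non-trivial normal subgroup of H, let x ∈ H, and let Φ ⊂ H∖{1} be finite. Then there is a non-trivial r ∈ xQ whose normal closure K in A misses Φ, and for which the action of A/K on X/K is good.

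**Proof of the Theorem.** Enumerate the pairs (w,xᵢ) with w ∈ F. Start from Proposition A and apply Proposition B once for each pair. Take x = xᵢ and let Q be the normal closure of w in the current group H. If w is already trivial, take Q = H.

This gives characteristic subgroups N₀ ≤ N₁ ≤ ⋯ of F. Put H_k = F/N_k, N = ⋃N_k and S = F/N. By construction, every non-trivial element of S normally generates S.

A finite tuple in F that generates S already generates some H_k. So (G1) gives (1), and S is simple.

If a proper subgroup of S has rank m ≤ n, lift m generators of it to F. In every H_k they generate a proper subgroup of rank exactly m, so they generate it freely. This gives (3). In particular S is torsion-free and infinite.

By (1), every epimorphism F → S has kernel N. An epimorphism F → S × S would give two such maps with different kernels. Hence rk Sᵏ ≥ n+1 for k ≥ 2, and [WW] gives (2).

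By (1), the map Aut(F) → Aut(S) is onto. An element of its kernel acts trivially on some H_k, so it lies in N_k by (G0). Thus Aut(S) = Aut(F)/N, which gives (4).

Finally, there are two choices at every step. We may use a relator r given by Proposition B, or add that r to Φ permanently and apply Proposition B to get another relator. This produces continuum many subgroups N. The resulting groups are non-isomorphic, because S determines N. ∎

## 4. Proof of Proposition A

Choose a cyclically reduced word g ∈ F such that:

- g is not a proper power;
- g contains every reduced word of length two;
- g is elliptic in no non-trivial splitting of F over a trivial or cyclic subgroup.

Generic words have these properties [CM]. By [Ge, Proposition 4.1], if infinitely many automorphisms of a hyperbolic group, pairwise distinct in its outer automorphism group, fix an element of infinite order, then the group splits over a virtually cyclic subgroup relative to that element. Hence

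(∗) ⟨g⟩ has finite index in its normaliser in Aut(F).

For generic g, statement (∗) also follows from [KSS].

### Walls

A **wall** is a partition of ∂F into two non-empty clopen sets that crosses none of its F-translates. Two partitions *cross* if all four intersections of their sides are non-empty. A wall **splits** a set if both of its sides meet that set. The group Aut(F) permutes the walls.

Every edge of the Cayley tree of any basis defines a wall. Two walls are **adjacent** if they come from edges with a common vertex in one such tree.

Let T be the standard Cayley tree, and number the vertices of the axis of g by ℤ. Projection to the axis gives a map π: ∂F → ℤ ∪ {±∞}. Put ∂_{≤t} = {π ≤ t}, ∂_{≥t} = {π ≥ t} and c = 2|g|. The next lemma is a form of Whitehead's cut-vertex argument.

**Lemma 4.1.** No wall splits both ∂_{≤t} and ∂_{≥t+c}.

*Proof.* Suppose that W does. Let Σ be the set of edges of T both of whose sides are split by W. It is finite because the sides of W are clopen, and it contains the segment [t,t+c] of the axis.

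Choose a vertex v incident to exactly one edge of Σ. Each other edge at v leads to a cylinder of ∂F that W does not split, while W splits the union of these cylinders. So two of them, C and C′, lie on opposite sides of W.

The segment [t,t+c] contains every turn. Hence some w ∈ F carries the edges leading to C and C′ into Σ. Then W splits both wC and wC′, so W crosses wW. This is a contradiction. ∎

Let a(W) be the least integer t such that W splits ∂_{≤t}.

**Lemma 4.2.**

(i) If W separates ξ from ζ, and π(ξ) ≤ π(ζ) are finite, then π(ξ) − c ≤ a(W) ≤ π(ζ).

(ii) If W and W′ are adjacent, then |a(W) − a(W′)| ≤ c.

*Proof.* (i) The wall W splits ∂_{≤π(ζ)} and ∂_{≥π(ξ)}. Apply Lemma 4.1.

(ii) Let C and C′ be the disjoint cylinders cut off by the two edges. The set C ∪ C′ and its complement form a wall W″. Put t = a(W), and suppose that a(W′) > t+c.

The set ∂_{≤t} is split by W but not by W′. The wall W′ does not split ∂_{≤t+c}, so it splits ∂_{≥t+c}, since these two sets intersect and cover ∂F. By Lemma 4.1, W does not split ∂_{≥t+c}. Hence W″ splits both ∂_{≤t} and ∂_{≥t+c}, which contradicts Lemma 4.1. ∎

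### The projection complex

Let 𝐘 be the Aut(F)-orbit of the subgroup ⟨g⟩. Distinct members of 𝐘 have disjoint pairs of endpoints ∂Y ⊂ ∂F. Define

d_Y(V,Z) = max { diam π(α⁻¹(∂V ∪ ∂Z)) : α ∈ Aut(F), α⟨g⟩ = Y }.

If β(g) = g^{±1}, then π∘β ∓ π is locally constant and ⟨g⟩-invariant on ∂F∖∂⟨g⟩, so it is bounded. By (∗), different choices of α therefore change the displayed diameter by a uniformly bounded amount. So in the estimates below we may use any one α.

**Lemma 4.3.** These functions satisfy (P0)–(P2).

*Proof.* **(P0).** Take Y = ⟨g⟩ and Z = ⟨h⟩ with h = α(g). Suppose that the endpoints of h project to s and s′, with s′−s > 2c(|g|+1). The axes of g and h in T then meet in [s,s′].

Let Wᵢ, i ∈ ℤ, be the consecutive walls along the axis of h in the Cayley tree of the basis α(x₁),…,α(xₙ). Then hWᵢ = W_{i+|g|}. The sequence a(Wᵢ) has steps of size at most c, and it is eventually s at one end and s′ at the other. So for some i, both a(Wᵢ) and a(hWᵢ) lie in (s,s′). They differ by at most c|g|.

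Define a′ in the same way as a, using the axis of h in T, numbered to agree with the axis of g on [s,s′]. Then a′(W) = a(W) whenever s < a(W) < s′. Also h shifts a′ by its translation length in T, which is therefore at most c|g|. The overlap s′−s now exceeds the sum of the translation lengths of g and h. So g and h commute, and Z = Y, a contradiction.

**(P1).** Suppose that d_Y(V,Z) and d_Z(V,Y) are both large. Take Y = ⟨g⟩ and ξ ∈ ∂V. By (P0), some edge on the axis of Z, in the Cayley tree associated with Z, separates ξ from both points of ∂Y. Its wall W also separates the two points of ∂Z.

Put t = max π(∂Z). By (P0) and symmetry, we may assume that π(ξ) ≥ t+c. Then W splits ∂_{≤t}, which contains ∂Z. It also splits ∂_{≥t+c}, which contains ξ and an endpoint of g. This contradicts Lemma 4.1.

**(P2).** By the *walls of* α⟨g⟩ we mean those along its axis in the Cayley tree of α(x₁),…,α(xₙ). By (P0) and Lemma 4.2, if Z and Z′ have equal or adjacent walls, then d_Y(Z,Z′) is bounded by a uniform constant.

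Every edge of every Cayley tree gives a wall of some member of 𝐘, because g contains every letter. The trees of the bases (y₁,y₂,…) and (y₁y₂,y₂,…) share a wall, namely that of the edge from 1 to the first basis element. Since Nielsen moves generate Aut(F), any V and Z are joined by a chain V = Z₀,…,Z_k = Z with all d_Y(Zᵢ,Zᵢ₊₁) uniformly bounded.

Let θ₁ be the constant in (P1). If Y is not in the chain and d_Y(V,Z) exceeds a uniform constant θ > 2θ₁, then there is i = i(Y) such that both d_Y(V,Zᵢ) and d_Y(Zᵢ,Z) exceed 2θ₁.

Suppose that i(Y) = i(Y′) = i with Y ≠ Y′. By (P1) we may assume that d_Y(Zᵢ,Y′) ≤ θ₁. Then d_Y(V,Y′) and d_Y(Z,Y′) exceed θ₁. So (P1) gives d_{Y′}(V,Z) ≤ 2θ₁, a contradiction. Thus i(·) is injective, which proves (P2). ∎

Let X be the resulting quasi-tree, with base vertex o = ⟨g⟩. The common stabiliser of o and another vertex meets ⟨g⟩ trivially, so it has bounded order by (∗). Hence Aut(F) acts acylindrically and vertex-transitively on X.

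Properties (G0) and (G1) are classical. Property (G2) holds because L-coarsely connected subsets of a quasi-tree are uniformly quasi-convex.

### Property (G3)

Fix k with (k−4)|g| > K₀. Let p = gᵏy be a reduced word, where y is a letter different from the first letter of g.

An occurrence of p in a reduced word w determines a translate of the axis of g, which [1,w] follows for length at least k|g| and then leaves. Distinct occurrences give distinct translates, and distinct translates overlap in length at most 2|g|. So each corresponding Y ∉ {o,wo} satisfies d_Y(o,wo) > K₀. Therefore

(4.4) w contains at most 2d(o,wo)+2 occurrences of p.

Let U be L-small. Its based Stallings graph has fewer than 3n maximal arcs, where the base vertex counts as an endpoint. Each arc is traversed by a basis element. By (4.4), each arc contains at most 2L+2 occurrences of p in either direction.

Let ω be an infinite reduced word that contains every finite reduced word. We claim that some prefix h₁ of ω cannot be read from the base vertex of any of these graphs.

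Otherwise, choose graphs that read longer and longer prefixes. After passing to a subsequence, they have the same combinatorial type, and each arc either has a constant label or has length tending to infinity. If the path reading ω ever enters an arc of the second kind, it first does so at a fixed time. That arc would then contain arbitrarily many occurrences of p, which is impossible.

So ω, and hence every reduced word, can be read in one fixed finite folded subgraph. That subgraph must cover the rose, because a finitely generated subgroup of infinite index has nowhere dense limit set. Thus some L-small U has finite index in F. Since rk U ≤ n, Schreier's formula gives U = F, a contradiction.

Now take a prefix h = h₁h₂ of ω such that h₂ contains more than 2L+2 occurrences of p. If U is L-small and u ∈ U, then u does not begin with h₁. So the reduced form of u⁻¹h ends with h₂, and (4.4) gives d(uo,ho) > L. This proves Proposition A. ∎

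## 5. Transverse elements and carriers

From now on fix a good action and a non-trivial normal subgroup Q of H.

A loxodromic g is **L-transverse** if, for each ε, the intersection of ⟨g⟩o with the ε-neighbourhood of αUo has bounded diameter, uniformly over α ∈ A and L-small U. This property is invariant under conjugation.

**Lemma 5.1.** For every L, the group Q contains arbitrarily many pairwise non-commensurable L-transverse loxodromics g with E(g) = ⟨g⟩.

*Proof.* By (F2), Q is non-elementary. The maximal finite subgroup that Q normalises is normalised by H and meets H trivially. It therefore centralises H, and is trivial by (G0). By (F3), choose non-commensurable loxodromics a, b ∈ Q with E(a) = ⟨a⟩ and E(b) = ⟨b⟩.

By hyperbolicity there is C₀ such that, for each y ∈ X, some e ∈ {a,b} has all Gromov products (y | eᵏo)_o at most C₀. Let h ∈ H move o far. Choose such an e for y = ho and such an e′ for y = h⁻¹o. For large k, put s = eᵏ and t = he′ᵏh⁻¹. Both lie in Q.

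A reduced word in s and t traces a broken geodesic whose segments correspond to h^{±1} and to powers of eᵏ and e′ᵏ. The Gromov products at its corners are at most C₀. So it is a quasi-geodesic whose subpaths lie within Hausdorff distance C₁ of geodesics, where C₁ is independent of h.

Thus D = ⟨s,t⟩ is free of rank two and non-elementary. A finite subgroup normalised by D lies in E(s) = ⟨e⟩, so it is trivial. Apply (F3) to D, and discard the at most two elements commensurable with a or b. It remains to show that, for a suitable h, every cyclically reduced word g that involves both s and t is L-transverse.

Let κ be the constant of (G2) for L, and put κ′ = κ+C₁+2δ. Choose h by (G3), with a large parameter that is at least L+2κ′.

If g is not L-transverse, then arbitrarily long subpaths of its periodic broken geodesic lie within κ′ of sets αUo. After translating, both o and ho lie within κ′ of one such set. Multiplying α on the right by an element of U, we may assume that d(o,αo) ≤ κ′. Then U′ = αUα⁻¹ is (L+2κ′)-small, and d(ho,U′o) ≤ 2κ′. This contradicts the choice of h. ∎

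### Carriers

Let ρ: F_m → H be a homomorphism, with m ≤ n. A **carrier** of ρ consists of:

- a based tree 𝒯 on which F_m acts freely, with finite quotient graph Θ;
- a ρ-equivariant map f: 𝒯 → X sending the base vertex to o, vertices to vertices, and edges to possibly constant geodesics.

The length of an edge is the length of its image. The length of the carrier is the sum of the lengths of the edges of Θ.

Equivalently, a carrier assigns a vertex z_v of X to each vertex v of Θ, with o at the base vertex, and a label h_e ∈ H to each oriented edge, with inverse labels on opposite orientations. Multiplying labels along loops gives ρ. An edge e from v to w has length d(z_v, h_e z_w).

Removing non-base vertices of valence one or two does not increase length. So ρ has a shortest carrier with fewer than 3n edges. We call such a carrier **taut** if, in addition, ρ is injective and ρ(F_m) ≠ H.

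A *point* of 𝒯 will mean a vertex, or a point of a non-constant edge that maps to a vertex of X. Let Z ⊂ X be the set of images of points. It contains ρ(F_m)o.

Suppose that every edge is either **short**, of length at most L, or **long**, of length greater than L′. Delete the interiors of the long edges from 𝒯. For each remaining component C, let Z_C be the image of its vertex set. For points a and b, let γ(a,b) be the path obtained from f([a,b]) by replacing each maximal subpath inside a component with a geodesic. We call these geodesics **connectors**.

**Lemma 5.2.** Given L, there is κ such that the following holds for all sufficiently large L′. In a taut carrier as above, every γ(a,b) is a (2,κ)-quasi-geodesic, and Z is κ-quasi-convex. Every connector lies within κ of a set αUo, where α ∈ A and U is 6nL-small.

*Proof.* The stabiliser of a component C has a basis of at most n loops, each of length at most 6nL. So Z_C is within Hausdorff distance 3nL of a set αUo with U a 6nL-small subgroup. By (G2), Z_C is uniformly quasi-convex. This proves the last assertion.

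Let a long edge leave C, with image [p,q]. We may equivariantly reattach its initial end to any other vertex of C, and the result is again a carrier of ρ. By minimality, p is a nearest point of Z_C to q. Hence, with a constant κ₁ depending only on L,

(5.3) d(q,z) ≥ d(q,p) + d(p,z) − κ₁ for all z ∈ Z_C.

We claim that, after increasing κ₁, any two distinct long edges [p,q] and [p′,q′] leaving C satisfy

(5.4) d(q,q′) ≥ d(q,p) + d(p,p′) + d(p′,q′) − κ₁.

This is a standard property of projections when d(p,p′) exceeds a constant depending on L. So if (5.4) fails, the unit-speed parametrisations y_s and y′_s of the two edges satisfy d(y_s,y′_s) ≤ c₁ for 0 ≤ s ≤ t. Here c₁ depends only on L. We can make the integer t as large as we wish by increasing κ₁, and we take L′ > 2t.

*Suppose that the two oriented edges lie in different orbits.* Subdivide the first at y_t, and equivariantly reattach the initial end of the second to this new vertex. This shortens the carrier by at least t−c₁ > 0, a contradiction. Since L′ > 2t, the move also works when the second edge is a translate of the reverse of the first.

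*Suppose that they lie in the same orbit.* Then y′_s = uy_s, where u has infinite order and preserves Z_C. By acylindricity there are R and B such that at most B elements move two points at distance at least R by at most 4δ each. Take t > 3(R+Bc₁+2δ).

For 0 ≤ k ≤ B, the element uᵏ moves y₀ and y_t by at most Bc₁. So for s ∈ [t/3,2t/3], the point uᵏy_s is within 2δ of some y_{s′}. These two points have distances s and s′ from Z_C, so |s−s′| ≤ 2δ. Thus the B+1 elements 1,u,…,u^B move both y_{t/3} and y_{2t/3} by at most 4δ. This contradiction proves (5.4).

By (5.3) and (5.4), γ(a,b) is an L′-local (1,κ₂)-quasi-geodesic, where κ₂ depends only on L. The local-to-global principle gives the first assertion. Since γ(a,b) stays uniformly close to Z, the set Z is uniformly quasi-convex. ∎

## 6. Proof of Proposition B

Put η = 1/(1000n²) and λ = η/10. Let μ be given by the small cancellation theorem, and fix an integer q ≥ max{1/λ, 1/μ}.

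### The relator

We choose scales 1 = L₁ < ⋯ < L_{3n+1} and pairwise non-commensurable loxodromics g₁,…,g_{9nq} ∈ Q with E(gᵢ) = ⟨gᵢ⟩. The gᵢ are divided into 3n consecutive **levels** of 3q elements each. Given L_j, use Lemma 5.1 to choose the elements of level j to be 6nL_j-transverse. Then choose L_{j+1} large enough for Lemma 5.2 and for Lemma 6.1 below.

A taut carrier has fewer than 3n edges. So for some j ≤ 3n it has no edge length in (L_j, L_{j+1}]. We call such a j its **level**, and apply Lemma 5.2 with L = L_j and L′ = L_{j+1}.

For a large parameter M, let kᵢ = ⌊M/τᵢ⌋, where τᵢ is the stable translation length of gᵢ. Put

r_M = x g₁^{k₁} g₂^{k₂} ⋯ g_{9nq}^{k_{9nq}} ∈ xQ.

Below, O(1) denotes a quantity bounded independently of M and of the carrier.

Let P_M be the r_M-periodic broken geodesic through o traced by this product. The segments corresponding to gᵢ^{kᵢ}, and their A-translates, are **blocks of type i**. Each has length M+O(1). By (F1), the Gromov products at the corners are O(1). So r_M is loxodromic with translation length 9nqM+O(1), and P_M is at Hausdorff distance O(1) from its axis.

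**Lemma 6.1.** If L_{j+1} is large enough in terms of L_j and the elements of level j, then the following holds for all large M. Consider a taut carrier of level j. Let P consist of q consecutive blocks of level j in a translate of P_M, and suppose that both endpoints of P lie within M/10 of γ(a,b). Then some subsegment of γ(a,b), contained in a single long edge, is at Hausdorff distance O(1) from a union of at least q/(20n) consecutive blocks of P.

*Proof.* All constants in this proof depend only on L_j and the elements of level j. Both P and γ(a,b) are uniform quasi-geodesics. So, away from the outer halves of its first and last blocks, P is at uniformly bounded Hausdorff distance from a subpath of γ(a,b).

Fix a constant C that is large compared with this bound. By (F1), there is t such that no geodesic of length t has translates in the C-neighbourhoods of two level-j blocks of different types. Require L_{j+1} > 2t.

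For each oriented long edge of Θ, call its first two subsegments of length t *test segments*. There are at most 12n of them. *Mark* a block of P if its C-neighbourhood contains a translate of a test segment. The blocks of P have distinct types, so at most 12n blocks are marked.

Hence there is a run of at least (q−12n)/(12n+1) consecutive unmarked blocks. Remove its first and last blocks. At least q/(20n) blocks remain. Let γ′ be the subpath of γ(a,b) that follows them.

Suppose that γ′ contains an endpoint of one of the long edges of γ(a,b). The adjacent segment of length 2t of that edge belongs to γ(a,b). Since M is much larger than t, this segment follows at most two consecutive blocks of the run. So one of its two halves lies within C of a single block of the run, and marks it. This is a contradiction.

Thus γ′ lies in one connector or in one long edge. For large M, Lemma 5.2 and transversality exclude a connector. ∎

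Now fix M large. Write r = r_M, let ℓ = 9nqM+O(1) be its translation length, and let K be its normal closure in A.

### Step 1. The small cancellation condition holds

Let Y be an axis of r, and suppose that diam π_Y(αY) > 4M. Then two consecutive blocks B and B′ of P_M lie within O(1) of αP_M.

By (F1), α⁻¹B has a long overlap with a block of P_M of the same type, which is rᵏB for some k. Likewise α⁻¹B′ has a long overlap with some r^{k′}B′. Since B and B′ are consecutive and ℓ is much larger than M, we have k = k′.

By (F1) again, r⁻ᵏα⁻¹ lies in a conjugate of ⟨gᵢ⟩ and in a conjugate of ⟨g_{i′}⟩, where i ≠ i′ are the two types. These subgroups intersect trivially, so α ∈ ⟨r⟩.

Since 4M ≤ μℓ, the small cancellation theorem applies. By (SC3), non-trivial elements of K move every point by at least ℓ/2. In particular K misses Φ for large M.

We use bars for images modulo K. From now on Y denotes any translate of the axis, with any origin and orientation. Let r_Y ∈ K be the conjugate of r^{±1} that translates Y by +ℓ.

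Let ρ̄: F_m → H̄ be a homomorphism, with m ≤ n. Among all carriers of all lifts ρ: F_m → H of ρ̄, choose a shortest one with fewer than 3n edges. Call it **optimal**. In Steps 2–5 we assume that this optimal carrier is taut.

### Step 2. For every Y, diam π_Y(Z) ≤ (1−η)ℓ

Suppose not. By quasi-convexity there are points a and b such that γ(a,b) is at Hausdorff distance O(1) from a segment of Y of length (1−η)ℓ.

This segment omits at most 9nqη+3 ≤ q cyclically consecutive blocks of a period. So it follows q consecutive blocks of the carrier's level. Since ηℓ > 2M, it follows at most one block of each type, even partially.

By Lemma 6.1, γ(a,b) runs along one long edge for length at least

qM/(20n) − O(1) = ℓ/(180n²) − O(1).

Subdivide Θ at the images of a and b. This cuts that stretch into at most three parts. So [a,b] crosses a lift of an edge e of the subdivided graph, where e has length at least ℓ/(540n²) − O(1) and this lift follows an entire block B.

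The path [a,b] crosses no other lift of e. Another lift would contain a segment following a translate of B. By (F1), that segment has only bounded overlap with blocks of other types, so it would also be at Hausdorff distance O(1) from B. The quasi-geodesic γ(a,b) would then follow B twice, which is impossible for large M.

Delete e from Θ, and add an edge e′ from the image of a to the image of b. Label e′ by the product of the labels along the image of [a,b]. That path crosses e exactly once, so sending e′ to it is a homotopy equivalence. We obtain a carrier of ρ in which e′ has length d(f(a),f(b)).

Multiplying the label of e′ by an element of K gives a carrier of another lift of ρ̄. Using r_Y^{±1}, we can thus reduce the length of e′ to at most ηℓ+O(1). Since η < 1/(540n²), this contradicts optimality for large M.

As ρ(F_m)o ⊂ Z and λ < η, property (SC3) now gives

(6.2) ρ(F_m) ∩ K = 1, so ρ̄ is injective.

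### Step 3. If y is a vertex with d_Y(o,y) ≤ λℓ for all Y, then d(ȳ,Z̄) = d(y,Z)

Choose k ∈ K and z ∈ Z that minimise d(ky,z). It suffices to show that k = 1.

Otherwise (SC3) gives Y with d_Y(y,ky) ≥ (1−λ)ℓ. Parametrise Y so that π_Y(o) = 0 and t = π_Y(ky) ≥ (1−2λ)ℓ. By Step 2, s = π_Y(z) ≤ (1−η)ℓ. Hence

d(ky,z) = d(ky,Y) + (t−s) + d(z,Y) + O(1).

There is z₀ ∈ Z with d(z₀,Y(0)) ≤ d(z,Y)+O(1). If s = O(1), take z₀ = z. Otherwise [o,z] passes within O(1) of Y(0), and quasi-convexity provides z₀. Therefore

d(ky,r_Y z₀) ≤ d(ky,Y) + |t−ℓ| + d(z,Y) + O(1).

But (t−s) − |t−ℓ| ≥ (η−4λ)ℓ. So d(r_Y⁻¹ky, z₀) < d(ky,z) for large M, a contradiction.

### Step 4. The set Z̄ is 4ℓ-quasi-convex

Take a geodesic in X̄ with endpoints in Z̄. Call one of its vertices *near* if it is within 2λℓ of Z̄. It suffices to show that each near vertex, other than the last, is followed within distance 3ℓ by another near vertex.

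Lift the part of the geodesic after a near vertex to a geodesic [p,v] with d(p,Z) ≤ 2λℓ. Then z = kv ∈ Z for some k ∈ K. We may assume that d(p,v) > 3ℓ. By quasi-convexity, every point of [p,z] at distance at least 3λℓ from p is within O(1) of Z.

If (v | z)_p ≥ ℓ, then the vertex of [p,v] at distance ⌊ℓ⌋ from p is within O(1) of Z, and we are done.

Otherwise k ≠ 1. By (SC3) there is Y with π_Y(z) = 0 and t = π_Y(v) ≥ (1−λ)ℓ. By Step 2,

s = π_Y(p) ≤ (1−η+2λ)ℓ + O(1) ≤ (1−7λ)ℓ.

So [p,v] follows Y from s to t. Since [p,v] projects to a geodesic, t−s ≤ ℓ/2+O(1), and hence s ≥ ℓ/3.

Thus [p,z] follows Y from s back to 0. This has two consequences. First, Y(0) is within O(1) of Z. Second, d(p,Y) = (v | z)_p + O(1) ≤ ℓ+O(1).

A vertex of [p,v] closest to Y((1−λ)ℓ) is therefore within λℓ+O(1) of r_Y Z, so its image is near. Its distance from p is positive and at most 2ℓ+O(1), as required.

### Step 5. A point far from Z̄

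Let M′ be larger than both 10M and the length of the carrier, and put y = (r_{M′})²o. We claim that

(6.3) d(ȳ,Z̄) > M′.

The constants O(1) below are also independent of M′.

First, d(y,Z) > M′. Otherwise some γ(a,b) runs from o to within M′ of y, so it passes within O(1) of the whole first period of P_{M′}. Lemma 6.1, with parameter M′, then gives an edge of length greater than M′. This is impossible.

Second, d_Y(o,y) ≤ 5M ≤ λℓ for every Y. Otherwise a subsegment of [o,y] follows three consecutive blocks of a translate of P_M, while it follows at most two blocks of P_{M′}. Then two blocks of different types overlap for length at least M/2−O(1), contrary to (F1).

Step 3 now gives (6.3). Since ρ̄(F_m)ō ⊂ Z̄ and ȳ ∈ H̄ō, we also get

(6.4) ρ̄(F_m) ≠ H̄.

### Step 6. The quotient action is good

The action is vertex-transitive, and (SC1) gives hyperbolicity and acylindricity.

**(G1).** Let Ū ≤ H̄ have rank m ≤ n. Take any epimorphism ρ̄: F_m → Ū, and let ρ be the lift given by an optimal carrier. There are two cases.

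- If ρ(F_m) = H, then Ū = H̄. By (G1) for H, we have m = n, and ρ̄ sends the standard basis to the image of a basis of F.
- If ρ(F_m) ≠ H, then ρ(F_m) is free by (G1). Its rank is exactly m, since it maps onto Ū. So ρ is injective and the carrier is taut. By (6.2) and (6.4), Ū is free and proper.

Applying this to Ū = H̄ and to the proper subgroups of H̄ proves (G1).

**(G2) and (G3).** Let Ū be L-small, and let ρ̄: F_m → Ū be the isomorphism given by its short basis. Lift each basis element to an element that moves o by at most L. This gives a carrier of length at most nL.

So an optimal carrier has length at most nL. It is taut, because ρ̄ is injective and not onto. The set Z̄ contains Ūō and lies within nL of it. Step 4 therefore gives (G2). For (G3), take M′ > max{10M, nL} and h = (r_{M′})². This element does not depend on Ū, and (6.3) gives d(h̄ō,Ūō) > L.

**(G0).** By (G1) and (G3), H̄ is non-elementary, so its centraliser is a finite normal subgroup of Ā. By (SC2), any element of this centraliser lifts to an element a ∈ A of finite order.

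An element of finite order moves some vertex by a distance bounded in terms of δ. So after conjugating we may assume that d(o,ao) = O(1). Each commutator [a,xᵢ] then lies in K and moves o by O(1). For large M it is trivial, by Step 1. Hence a centralises H, and a = 1.

This proves Proposition B and completes the proof of the Theorem. ∎
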